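\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hmarginratio=1:1,top=32mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Pk}{\mathcal P_\kappa}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\too}[1]{\xrightarrow{#1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1}}

\begin{document}

\title[Critically pinned planar interfaces are fractal]{Critically pinned interfaces in planar random threshold media are fractal}
\author{Claude}
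\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe driven interfaces with overhangs at their depinning threshold in a planar random medium. More precisely, each site of $\Z^2$ carries an independent random threshold and is invaded once that many of its neighbors are invaded. This model contains domain walls of the zero-temperature random field Ising model as well as cooperative epidemics. For every threshold law other than the constant two, we prove that the front is either pinned with exponential tails, or ballistic, or satisfies the box-crossing property of critical percolation. In the last case the invaded region has density zero and its boundary is fractal. Hence there is no compact self-affine phase and no tricritical point in two dimensions, as conjectured by Drossel and Dahmen and by Grassberger. The main tool is an estimate showing that two sources cannot cooperate over long distances.
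\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We ask what a driven interface looks like when a random medium is just able to stop it. We work in dimension two and allow the interface to form overhangs. The sites $x\in\Z^2$ carry independent thresholds $\theta_x\in\{1,2,3,4,\infty\}$ with common law $\mu$, and the invaded set evolves by
\begin{equation}\label{evol}
A_{t+1}=A_t\cup\{x: \text{at least $\theta_x$ nearest neighbors of $x$ lie in } A_t\}.
\end{equation}
If only the values $1$ and $\infty$ occur, then \eqref{evol} explores a cluster of site percolation. The intermediate values act as a surface tension, since they let concave parts of the front advance more easily than convex ones.

When the thresholds are lowered, the front passes from a pinned to a moving regime. Simulations of \eqref{evol} and of its analogue on $\Z^3$ have produced three pictures of the front at the transition \cite{JR91,JR92}:
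\begin{itemize}
\item it consists of flat pieces aligned with the lattice (faceted growth);
\item it is a rough, self-affine surface behind which a positive fraction of the sites is invaded, so that the invaded density jumps at the transition (compact growth);
\item it bounds a set of density zero that resembles a critical percolation cluster (fractal growth).
\end{itemize}
In dimension three, compact and fractal growth are both expected to occur and to be separated by a tricritical point \cite{JMS04,BPG12}. In dimension two the simulated clusters also look compact when the disorder is weak. Drossel and Dahmen \cite{DD98} predicted that this is a finite-size effect. Grassberger \cite{Gra18} conjectured more generally that critically pinned planar interfaces always behave as in percolation, so that there is neither a compact phase nor a tricritical point. Many numerical studies have claimed otherwise, see Section~\ref{s_lit}.

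We prove that the compact phase and the tricritical point do not exist for \eqref{evol}. The only law that we exclude is the Dirac mass $\delta_2$, under which growth is faceted.

\begin{theorem}[Informal main result]\label{informal}
Let $\mu\ne\delta_2$. Then the front is pinned with exponential tails, or it moves at positive speed, or $\mu$ is critical. For critical $\mu$, rectangles of any fixed shape are crossed with probability bounded away from $0$ and $1$ uniformly in their size. Moreover, a single site invades only a finite set, the invaded density decays like a power of the distance to the source, and invaded paths of diameter $n$ have length at least $n^{1+c}$.
\end{theorem}

The precise statement is Theorem~\ref{main}. A first consequence concerns the generalized epidemic process of \cite{JMS04,BPG12}. Here each infected site attacks each neighbor once, and the $k$-th attack on a healthy site succeeds with probability $p_k$. The final outbreak is described by \eqref{evol} with $\mu(k)=p_k\prod_{j<k}(1-p_j)$.

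\begin{corollary}[No discontinuous outbreaks]\label{epidemic}
Let $\vartheta(p)$ be the probability that a single infected site causes an infinite outbreak on $\Z^2$. If $p\in[0,1]^4$ lies in the closure of $\{\vartheta=0\}$ and $(p_1,p_2)\neq(0,1)$, then $\vartheta(p)=0$ and $\vartheta$ is continuous at $p$. The density $\limsup_{|x|\to\infty}\Pm[x\text{ is infected}]$ also vanishes and is continuous at $p$.
\end{corollary}

Our main application is the driven random field Ising model at zero temperature. Fix a coupling $J>0$, an external field $H$ and i.i.d.\ random fields $\xi_x$. A minus spin at $x$ flips if it has a plus neighbor and $J\sum_{y\sim x}s_y+\xi_x+H>0$. In the strip $[1,L]\times\N_0$, start with plus spins in the row $0$ and minus spins elsewhere, and keep the spins outside the strip minus. Let $\mathcal A_L$ be the final plus region. When it is finite, let $h_L(i)$ be its maximal height in the column $i$. The \emph{wall} $\Gamma_L$ consists of the sites of $\mathcal A_L$ adjacent to the infinite minus component of the strip.

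\begin{theorem}[The planar domain wall]\label{rfim}
Assume that the law of $\xi_0$ has no atoms and that its support is an interval, possibly unbounded, of length greater than $2J$. Then there are $H_c\in\mathbb R$ and $c>0$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For $H<H_c$, we have $\max h_L\le C(H)\log L$ with probability tending to one as $L\to\infty$.
\item For $H=H_c$ and every $\eps>0$ there is $C$ such that, for large $L$ and with probability at least $1-\eps$,
\[
C^{-1}L\le\max h_L-\min h_L\le\max h_L\le CL,\qquad L^{1+c}\le|\Gamma_L|\le|\mathcal A_L|\le L^{2-c}.
\]
\item For $H>H_c$, with probability tending to one the height $L$ is reached at a time between $L/v_+(H)$ and $L/v_-(H)$. Here $0<v_-\le v_+$, and $v_+(H)\to0$ as $H\downarrow H_c$.
\end{enumerate}
\end{theorem}

This covers Gaussian fields of any positive variance and uniform fields on $[-\Delta,\Delta]$ with $\Delta>J$. The condition on the support cannot be weakened, because otherwise $\mu=\delta_2$ for some $H$. By part (b), the width of the critical wall grows with exponent exactly one at every such disorder strength.

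The conjecture in \cite{Gra18} also predicts that all critical exponents equal those of percolation. We do not prove this. Nor do we treat the variant of the Ising dynamics in which spins may flip away from the front.

\subsection{Structure of the paper}
Section~\ref{s_lit} reviews earlier work and Section~\ref{s_set} fixes the notation. Section~\ref{s_main} contains the precise main result and an outline of its proof. After the preliminaries in Section~\ref{s_pre}, we bound the cooperation between sources in Section~\ref{s_coop} and prove a crossing theorem in Section~\ref{s_rsw}. The proof of the main result is completed in Section~\ref{s_crit}, and Theorem~\ref{rfim} is derived in Section~\ref{s_rfim}.

\subsection{Statement on AI Use}
This paper, including its proofs, was produced by a large language model.

\section{Related literature}\label{s_lit}

\subsection{Physical motivation}
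Ji and Robbins \cite{JR91,JR92} used \eqref{evol} to model magnetic domain growth and compared it with fluid invasion in porous media. Janssen, M\"uller and Stenull \cite{JMS04} developed a field theory for the tricritical point of cooperative epidemics. The simulations in \cite{BPG12} locate this point in dimensions three and higher and find none in the plane, in agreement with \cite{DD98}. In contrast, roughness exponents that vary with the disorder strength were reported for the planar Ising wall in \cite{QZZ12}. Further conflicting claims are listed in \cite{Gra18}, where they are attributed to very slow crossovers. All of these works are numerical or heuristic.

\subsection{Pinning and depinning}
Rigorous results mostly concern the two sides of the transition. Pinning at small forces was proved in \cite{DDS11}. Criteria for positive speed were given by Bodineau and Teixeira \cite{BT15} for height functions and by Fischer and Ingmanns \cite{FI26} for planar forced curvature flow. From the latter paper we use, in a lattice form, the stitching lemma and the chaining of boxes crossed in opposite directions.

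In equilibrium, quenched disorder rounds first-order transitions in two dimensions \cite{AW90}. That theorem does not apply here, because the final states of \eqref{evol} are only metastable. We know of no earlier proof of continuity or of crossing estimates at the threshold of \eqref{evol} in the cooperative case.

\subsection{Percolation theory}
The box-crossing property of critical percolation rests on the theorem of Russo \cite{Rus78} and Seymour and Welsh \cite{SW78}. It was extended to symmetric, positively associated random sets in \cite{KT23}. In our model there is no underlying random set whose connections describe the invasion. The relation ``$S$ invades $T$'' is not symmetric, and two sources together may invade much more than they do separately.

We use Russo's idea of reflecting an extremal crossing. Our estimates on cooperation play a role similar to that of the gluing lemmas for percolation in slabs \cite{DST16,NTW17}, although the proofs are different. The lower bound on path lengths adapts the method of Aizenman and Burchard \cite{AB99}. Uniqueness of the critical point follows the decision tree approach of \cite{DRT19}.

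\section{Setting and Assumptions}\label{s_set}

Intervals are subsets of $\Z$, and $\Lambda_n=[-n,n]^2$. Adjacency, paths, connectedness and $\dist$ refer to the nearest-neighbor graph. A $*$-path may also take diagonal steps. We write $T^R=\{x:\dist(x,T)\le R\}$. Unless stated otherwise, constants $c,C>0$ may depend on $\mu$ and on fixed aspect ratios.

\subsection{Threshold laws}
A site is \emph{weak} if $\theta_x=1$ and \emph{strong} if $\theta_x\ge3$. We will often use that a strong site cannot be invaded while two of its neighbors are uninvaded. For $\kappa>0$, let $\Pk$ be the set of laws under which both kinds of sites have probability at least $\kappa$.

An event is \emph{increasing} if it is preserved when thresholds are lowered. By Harris' inequality, two increasing events are positively correlated, and so are two decreasing events.

\subsection{Set evolutions}
Given a source $S$ and a domain $D$, run \eqref{evol} from $A_0=S$, allowing only sites of $D$ to be added. We write $\cl S_D=\bigcup_tA_t$ and omit $D$ if $D=\Z^2$. The notation $S\too DT$ means $\cl S_D\cap T\ne\emptyset$. The set invaded from the outside of $Q$ is $\I(Q)=\cl{\Z^2\setminus Q}$. By monotonicity,
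\begin{equation}\label{wired}
\cl S_D\subset\I(Q)\qquad\text{whenever }S\cap Q=\emptyset.
\end{equation}
The two order parameters $\pi_\infty$ and $\vartheta_\infty$ are the limits of the nonincreasing sequences
\[
\pi_n=\Pm[0\in\I(\Lambda_n)],\qquad\vartheta_n=\Pm[\cl{\{0\}}\not\subset\Lambda_n].
\]

\subsection{Box criteria}
Let $\tau(a,b)$ be the time at which the evolution from $\{0\}\times[1,b]$ in the domain $[1,a]\times[1,b]$ reaches the column $a$. If this time is finite, the rectangle is \emph{crossed} to the right. Crossings in the other directions are defined by symmetry. The probability
\[
f(a,b)=\Pm[\tau(a,b)<\infty]
\]
is nonincreasing in $a$ and nondecreasing in $b$.

The box $x+\Lambda_n$ is \emph{shielded} if it is disjoint from $\I(x+\Lambda_{2n})$. It is \emph{confined} if $\cl{x+\Lambda_n}\subset x+\Lambda_{2n}$. Let $g(n)$ be the probability that $\Lambda_n$ is not shielded.

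\begin{definition}[The three types of laws]
Let $\eps_0=\frac18(16e)^{-882}$. A law $\mu$ is \emph{pinned} if $g(n)<\eps_0$ for some $n\ge1$, \emph{ballistic} if $f(2n,n)>1-\eps_0$ for some $n\geq1$, and \emph{critical} if it is neither.
\end{definition}

The first two conditions are open in $\mu$ and monotone for the stochastic order.

\section{Main Result and the Strategy for the Proof}\label{s_main}

\subsection{The main result}

\begin{theorem}[Main result]\label{main}
Let $\mu\ne\delta_2$ and $\rho\in\N$. Then $\mu$ is of exactly one type, and the following holds for all $n\ge1$.
\begin{enumerate}[label=(\alph*)]
\item If $\mu$ is pinned, then $\pi_n+\vartheta_n\le Ce^{-cn}$.
\item If $\mu$ is ballistic, then $\pi_\infty,\vartheta_\infty>0$ and $\Pm[\tau(\rho n,n)\le Cn]\ge1-Ce^{-cn}$.
\item If $\mu$ is critical, then
\begin{gather}
c\le f(\rho n,n)\le f(n,\rho n)\le1-c,\label{bxp}\\
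\pi_n\ge c/n,\qquad\pi_n+\vartheta_n\le Cn^{-c}.\label{arms}
\end{gather}
With probability at least $1-C\exp(-n^c)$,
\begin{equation}\label{tort}
\text{every $*$-path in $\I(\Lambda_{10n})$ from $\Lambda_n$ to $\Z^2\setminus\Lambda_{2n}$ has at least $n^{1+c}$ steps.}
\end{equation}
\item If $\mu$ is critical, then $(1-s)\mu+s\delta_1$ is ballistic for all $s\in(0,1]$. For every law $\mu'$ within total variation distance $\eps\in(0,1]$ of $\mu$,
\[
\pi_\infty(\mu')+\vartheta_\infty(\mu')\le C\eps^c,\qquad\lim_{L\to\infty}\Pm_{\mu'}[\tau(L,L)\le c\eps^{-c}L]=0.
\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{epidemic}]
Ballistic laws form an open set on which $\vartheta_\infty>0$. So the law corresponding to $p$ is not ballistic, and $\vartheta_\infty=\pi_\infty=0$ at $p$. Both quantities are infima of continuous functions of $p$, and are therefore continuous where they vanish. The density is at most $\pi_\infty$ by \eqref{wired}.
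\end{proof}

\subsection{Strategy of the proof}
Parts (a) and (b) follow by coarse graining. For \eqref{bxp} we need to turn crossings of a rectangle in the short direction into crossings in the long direction. The first move in such an argument is to replace a long source by a short piece of it, and this is exactly what cooperation obstructs. We proceed in three steps.
\begin{enumerate}
\item Let two sources grow separately until they stop. New growth can only start at sites that touch both final sets. Since $K_{3,3}$ is not planar, at most two of these sites are visible from a given target. Hence a bounded number of strong sites prevents all cooperation (Proposition~\ref{weakadd}).
\item This suffices for a crossing theorem for probabilities close to one. It follows that, unless $\mu$ is ballistic, boxes of all sizes are confined and shielded with uniformly positive probability.
\item Confinement can then be used on many scales around the point where the two sets meet. Cooperation dies out with high probability (Proposition~\ref{asymadd}), so the crossing theorem extends to probabilities that are merely bounded below.
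\end{enumerate}
The fractal estimates follow because the invaded set has to avoid shielded boxes on all scales.

\section{Preliminaries}\label{s_pre}

We use three immediate properties of the evolution, often without comment.
\begin{enumerate}[label=(E\arabic*)]
\item If $S'\subset\cl S_D$ and $D'\subset D$, then $\cl{S'}_{D'}\subset\cl S_D$.
\item A site invaded at time $t$ is joined to $S$ by an invaded path of at most $t$ steps. In particular, $\cl S_D$ is connected if $S$ is.
\item\label{markov} For finite $A$, the event $\{\cl S_D=A\}$ is the intersection of an event determined by the thresholds in $A$ with lower bounds on individual thresholds adjacent to $A$. Hence, conditionally on finitely many such final sets, the thresholds outside their union are independent and stochastically at least $\mu$.
\end{enumerate}

\subsection{Stitching and chains of squares}
The next two lemmas are lattice versions of arguments in \cite[Section~5]{FI26}.

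\begin{lemma}[Stitching]\label{stitch}
Let $A=\cl S_D$ and $B=\cl{S'}_D$. Every site of $A\setminus B$ is joined to $S\setminus B$ by a path in $A\setminus B$. In particular, if $S\too DT$ and every path in $D\cup S$ from $S$ to $T$ meets $S'$, then $S'\too DT$.
\end{lemma}

\begin{proof}
A site $x\in A\setminus(B\cup S)$ has at least $\theta_x$ neighbors that were invaded earlier in the evolution from $S$. They do not all lie in $B$, since otherwise $x\in B$. Pass to one outside $B$ and repeat. For the second claim, a site of $(A\cap T)\setminus B$ would be joined to $S$ by a path avoiding $S'$.
\end{proof}

Fix $n$ and let $Q_v=nv+[1,n]^2$ for $v\in\Z^2$. Call $v$ \emph{good} if, for each neighbor $v'$, the rectangle $Q_v\cup Q_{v'}$ is crossed lengthwise in both directions. Then $Q_v$ itself is crossed in all four directions. A set \emph{spans} $Q_v$ if it contains a left-right path and a top-bottom path of $Q_v$.

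\begin{lemma}[Chains of good squares]\label{chain}
Let $v,v'$ be adjacent and good. A set that spans $Q_v$, evolving in $Q_v\cup Q_{v'}$, spans $Q_{v'}$ after time $2n^2$. The $n$ sites adjacent to the left side of $Q_v$, evolving in $Q_v$, span $Q_v$ after time $n^2$. In particular, $f(kn,n)\ge f(2n,n)^{8k}$.
\end{lemma}

\begin{proof}
Say $v'=v+(1,0)$. By Lemma~\ref{stitch}, a top-bottom path of $Q_v$ invades the right column of $Q_{v'}$. Its final set is connected, so it contains a left-right path $\gamma$ of $Q_{v'}$. By Lemma~\ref{stitch} again, the connected set $\cl\gamma_{Q_{v'}}$ meets both the top and the bottom row of $Q_{v'}$. The second claim is proved in the same way. An evolution in a finite domain $D$ stops by time $|D|$, which gives the time bounds. The last claim follows from Harris' inequality.
\end{proof}

\begin{lemma}[Closing a bounded gap]\label{gap}
Let $\mu\in\Pk$, let $D$ be a rectangle or a strip, and let $T$ be a rectangle that meets $D$. If $S$ is finite and $\dist(S,T)>R$, then $\Pm[S\too DT]\ge\kappa^R\,\Pm[S\too DT^R]$.
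\end{lemma}

\begin{proof}
Stop the evolution when it first meets $T^R$, at a site $x$. The stopped evolution does not depend on the thresholds in $T^{R-1}$. A shortest path from $x$ to $T$ lies in $D$, and its $R$ further sites lie in $T^{R-1}$. They are all weak with conditional probability at least $\kappa^R$.
\end{proof}

\subsection{Pinned and ballistic laws}

\begin{lemma}[Peierls estimate]\label{peierls}
Let each site of $\Z^2$ be bad with probability at most $8\eps_0$, independently for any family of sites with mutual $\ell^\infty$-distances greater than $20$. The probability that some self-avoiding $*$-path of $N$ sites from a given site has at least $N/2$ bad sites is at most $e^{-N}$.
\end{lemma}

\begin{proof}
There are at most $16^N$ choices of the path and of its bad sites. At least $N/882$ of the bad sites are congruent modulo $21$, so each choice has probability at most $(16e)^{-N}$.
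\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a) and (b)]
Let $g(n)<\eps_0$, and call $v$ bad if $nv+\Lambda_n$ is not shielded. If $0\in\I(\Lambda_L)$, then a path in $\I(\Lambda_L)$ joins $0$ to the outside of $\Lambda_L$. By \eqref{wired}, it yields a self-avoiding $*$-path from $0$ of at least $L/n-3$ bad sites. Hence $\pi_L\le Ce^{-cL}$. Moreover, $\vartheta_L\le8(L+1)\pi_L$ by \eqref{wired}.

Now let $f(2n,n)>1-\eps_0$, and call $v$ bad if it is not good. Consider the coarse rectangle with $\ell=\lfloor L/n\rfloor$ rows and $\lceil\rho L/n\rceil$ columns. By Lemma~\ref{peierls}, with probability at least $1-Ce^{-cL}$ each of its top-bottom $*$-paths contains at least $\ell/2$ good sites. Planar duality and Menger's theorem then give $\ell/2$ disjoint left-right paths of good sites. The shortest has at most $C\ell$ sites, so $\tau(\rho L,L)\le CL$ by Lemma~\ref{chain}.

Lemma~\ref{peierls}, applied to bad $*$-circuits, also shows that $0$ lies in an infinite good cluster with positive probability. We have $\mu(1)>0$ because $f(2n,n)>0$. By Harris' inequality we may therefore require in addition that all sites of $\Lambda_n$ are weak. On this event, Lemma~\ref{chain} shows that $\cl{\{0\}}$ is infinite and that $0\in\I(\Lambda_L)$ for all $L$. Thus $\pi_\infty,\vartheta_\infty>0$. In particular, no law is both pinned and ballistic.
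\end{proof}

\begin{lemma}[Degenerate laws]\label{degenerate}
Every critical law $\mu\ne\delta_2$ belongs to $\Pk$ for some $\kappa>0$.
\end{lemma}

\begin{proof}
Suppose there are weak sites but no strong ones. Then the columns of a rectangle fill one after the other as long as each contains a weak site. So $f(2n,n)\ge1-2n(1-\mu(1))^n$, and $\mu$ is ballistic.

Suppose there are strong sites but no weak ones. Then a box $\Lambda_k$ with four strong corners is never entered from outside. Trying $k\in[n,2n]$ gives $g(n)\to0$, so $\mu$ is pinned.
\end{proof}

\section{Bounding the cooperation between two sources}\label{s_coop}

In this section $D,S_1,S_2$ are pairwise disjoint finite sets, and $S_1,S_2$ are nonempty and connected. The set $T$ is a \emph{target}, by which we mean a finite rectangle with at least two sites in each direction. It need not be contained in $D$. We write
\[
A_i=\cl{S_i}_D,\qquad A=A_1\cup A_2,\qquad U_1=A_1\setminus A_2,\qquad U_2=A_2\setminus A_1.
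\]
Then $\cl{S_1\cup S_2}_D=\cl A_D$. Each $U_i$ contains $S_i$, so it is connected by Lemma~\ref{stitch}. Since $\Z^2$ has no $K_{3,3}$ minor,
\begin{equation}\label{k33}
\text{at most two sites outside three disjoint connected sets are adjacent to all three.}
\end{equation}

\begin{lemma}[Cooperation passes through few gates]\label{gates}
Assume $A\cap T=\emptyset$. There are sets $Y\subset V\subset\Z^2\setminus A$, determined by $(A_1,A_2)$, such that $T\subset V$, $|Y|\le8$, and the following holds.
\begin{enumerate}[label=(\roman*)]
\item Every $x\in(V\setminus Y)\cap D$ has fewer than $\theta_x$ neighbors in $A$.
\item If all sites of $Y$ are strong, then $\cl A_D\cap V=\emptyset$.
\item In any case, $\cl A_D\cap V\subset\cl{A\cup Y}_{V\cap D}$.
\item All sites of $Y$ are within distance $3$ of $A$.
\item If $U_1$ and $U_2$ have a common neighbor outside $A\cup T$, then every site of $V$ belongs to a $2\times2$ square contained in $V$.
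\end{enumerate}
\end{lemma}

\begin{proof}
\step{Step 1: Construction.}
Let $Z$ be the set of common neighbors of $U_1$ and $U_2$ outside $A\cup T$. Let $W$ be the component of $T$ in $\Z^2\setminus(A\cup Z)$. By \eqref{k33}, at most two sites of $Z$ are adjacent to $W$. Each of them has at most two neighbors in $W$, so at most four sites of $W$ are adjacent to $Z$.

Let $V$ be the union of all finite $2$-connected subsets of $W$ that contain $T$. We call the components of $W\setminus V$ \emph{pockets}. A pocket is adjacent to exactly one site of $V$, since otherwise a path through it would enlarge $V$. We call that site the \emph{gate} of the pocket and of its sites. A site of $V$ is its own gate. Let $Y$ consist of the gates of the sites of $W$ adjacent to $Z$, together with the corners of $T$ adjacent to $A$. Then $|Y|\le8$.

\step{Step 2: Proof of (i)--(iii).}
Let $V^+$ be the union of $V$ and the pockets whose gate is not in $Y$, and let $x\in V^+\setminus Y$. Then $x$ is not adjacent to $Z$, so all its neighbors lie in $V^+\cup A$. Also, $x$ is not adjacent to both $U_1$ and $U_2$. For $x\notin T$ this holds because $x\notin Z$. For $x\in T$ it holds by the choice of $Y$, because only the corners have two neighbors outside $T$. Thus the neighbors of $x$ in $A$ all lie in one set $A_i$. If $x\in D$, there are fewer than $\theta_x$ of them, which proves (i).

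Consequently, in the evolution from $A$, a site of $V^+\setminus Y$ is invaded only after one of its neighbors in $V^+$. The first invaded sites of $V^+$ therefore lie in $Y$. Each site of $Y$ has two neighbors in $V$, so (ii) follows. For the same reason, a pocket in $V^+$ is entered only after its gate is invaded. Hence a site of $V\setminus Y$ receives support only from $A\cup V$, and (iii) follows by induction on time.

\step{Step 3: Proof of (iv) and (v).}
We use that a finite $2$-connected subset of $W$ sharing two sites with $V$ is contained in $V$. If $x\in V$ and $\dist(x,A)\ge4$, then $x+\Lambda_1$ avoids $A\cup Z$ and so lies in $V$. Such an $x$ is adjacent neither to $A\cup Z$ nor to a pocket, so $x\notin Y$.

If $Z\ne\emptyset$, then $A\cup Z$ is connected, and hence so is $\Z^2\setminus W$. A site $x\in V$ lies on a cycle in $V$, and $\Z^2\setminus W$ lies on one side of this cycle. Take an edge of the cycle at $x$ and the lattice face adjacent to it on the other side. The four corners of this face lie in $W$, and therefore in $V$.
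\end{proof}

\begin{proposition}[Cooperation can be prevented at bounded cost]\label{weakadd}
For $\mu\in\Pk$,
\[
1-\Pm[S_1\cup S_2\too DT]\ge\kappa^8\bigl(1-\Pm[S_1\too DT]\bigr)\bigl(1-\Pm[S_2\too DT]\bigr).
\]
\end{proposition}

\begin{proof}
By Harris' inequality, $\Pm[A\cap T=\emptyset]$ is at least the product of the two brackets. Given $(A_1,A_2)$, all sites of $Y$ are strong with probability at least $\kappa^8$ by \ref{markov}. Now apply Lemma~\ref{gates}(ii).
\end{proof}

A stronger conclusion holds if, for some $c_0>0$,
\begin{equation}\label{conf}
\Pm[\Lambda_r\text{ is confined}]\ge c_0\qquad\text{for all }r\ge1.
\end{equation}

\begin{proposition}[Cooperation dies out on large scales]\label{asymadd}
Let $\mu\in\Pk$ satisfy \eqref{conf}. For every $\eps>0$ there is $R=R(\eps,\kappa,c_0)$, independent of $D,S_1,S_2,T$, such that
\[
\Pm[S_1\cup S_2\too DT]\le\Pm[S_1\too DT^R]+\Pm[S_2\too DT^R]+\eps.
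\]
\end{proposition}

\begin{proof}
\step{Step 1: Confining several boxes.}
We claim that there is a universal $C_1\in\N$ with
\begin{equation}\label{several}
\Pm\bigl[|\cl{Y+\Lambda_r}|\le C_1r^2\bigr]\ge c_0^8\qquad\text{for all $r\ge1$ and $|Y|\le8$.}
\end{equation}
Start with the centers $Y$ and the radius $s=r$. While two centers are within $\ell^\infty$-distance $7s$, discard one of them and replace $s$ by $8s$. In the end, $Y+\Lambda_r$ is covered by at most eight boxes of radius $s\le8^7r$ whose doubles are more than $2$ apart. With probability at least $c_0^8$ all of them are confined. Their final sets then do not interact, which proves \eqref{several}.

\step{Step 2: Setting up the scales.}
Let $r_1=1$ and $r_{j+1}=C_1r_j^2+4$. Choose $k$ with $(1-c_0^8\kappa^{64})^k\le\eps$, and put $R=r_{k+1}+3$. Condition on $(A_1,A_2)$ with $\dist(A,T)>R$. It suffices to show that $A\too DT$ has conditional probability at most $\eps$.

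If $U_1$ and $U_2$ have no common neighbor outside $A\cup T$, then $\cl A_D=A$ and there is nothing to prove. Otherwise all parts of Lemma~\ref{gates} apply. Let $d_V$ be the graph distance in $V$, and set
\[
K_j=\{x\in V:d_V(x,Y)\le r_j\},\qquad G_j=\cl{K_j}_{V\cap D}.
\]
By Lemma~\ref{gates}(iv), $K_{k+1}\cap T=\emptyset$. Every component of $G_j$ meets $Y$. So if $|G_j|\le C_1r_j^2$, then all sites within $d_V$-distance $4$ of $G_j$ belong to $K_{j+1}$.

\step{Step 3: Stopping the growth on one scale.}
Let $j\le k$ and assume $|G_j|\le C_1r_j^2$. Let $Z'$ be the set of sites in $V\setminus G_j$ adjacent to both $G_j$ and $A$. Let $W'$ be the component of $T$ in $V\setminus(G_j\cup Z')$. The sets $G_j$ and $A$ have at most eight and two components. By \eqref{k33}, at most $32$ sites of $Z'$ are adjacent to $W'$. Call their neighbors in $W'$ \emph{exposed}. There are at most $64$ exposed sites.

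While some exposed site has fewer than two neighbors in $W'$, delete it from $W'$ and declare its remaining neighbor, if there is one, exposed. This does not increase the number of exposed sites. It also never deletes a site of a $2\times2$ square contained in $W'$. By Lemma~\ref{gates}(v), every $x\in W'$ with $d_V(x,G_j)\ge4$ lies in such a square. Hence the procedure ends, $T$ remains in $W'$, and all exposed sites lie in $K_{j+1}\setminus G_j$.

Let $E_j$ be the event that $|G_j|\le C_1r_j^2$ and all finally exposed sites are strong. We claim that on $E_j$ the evolution from $A\cup Y$ in $V\cap D$ never enters $W'$. Otherwise, let $x$ be one of the first sites of $W'$ that it invades. Then $x$ is not exposed, since exposed sites are strong and have two neighbors in $W'$. So $x$ has no neighbor that is deleted or in $Z'$, and its earlier invaded neighbors lie in $A\cup G_j$. Since $x\notin Z'$, they all lie in $A$ or all lie in $G_j$. The first case contradicts Lemma~\ref{gates}(i), because $Y\subset G_j$. The second would give $x\in G_j$. This proves the claim. By Lemma~\ref{gates}(iii), $A\too DT$ fails on $E_j$.

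\step{Step 4: Conclusion.}
Given $(A_1,A_2)$, the event $E_j$ is determined by the thresholds in $K_{j+1}\setminus K_j$. So $E_1,\dots,E_k$ are conditionally independent by \ref{markov}. By \ref{markov} and \eqref{several}, the bound on $|G_j|$ holds with conditional probability at least $c_0^8$. Given $G_j$ as well, the exposed sites are strong with probability at least $\kappa^{64}$. Thus all $E_j$ fail with conditional probability at most $\eps$.
\end{proof}

\section{Turning short crossings into long crossings}\label{s_rsw}

We work in the strip $\Sigma=\Z\times[1,n]$.

\subsection{The lowest invasion and its mirror image}
An invaded path needs support from nearby sites, so it is not clear that a lowest crossing exists. The next lemma provides a substitute. Let $S=[a,b]\times\{0\}$ with $-M<a\le b<0$, and let $\Sigma^-=[1-M,0]\times[1,n]$. We surround $\Sigma^-$ by $S$ and by the two disjoint connected sets
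\begin{align*}
O&=([-M,a-1]\times\{0\})\cup(\{-M\}\times[0,n+1])\cup([-M,0]\times\{n+1\}),\\
X&=([b+1,1]\times\{0\})\cup(\{1\}\times[0,n]).
\end{align*}
Call $W\subset\Sigma^-$ \emph{dispensable} if $W\cup O$ is connected and $\cl S_{\Sigma^-\setminus W}$ meets the column $0$.

\begin{lemma}[The lowest invasion]\label{lowest}
If $\cl S_{\Sigma^-}$ meets the column $0$, then there is a largest dispensable set $W^*$. The event $\{W^*=W\}$ is determined by the thresholds in $\Sigma^-\setminus W$. With $B^*=\cl S_{\Sigma^-\setminus W^*}$,
\begin{enumerate}[label=(\roman*)]
\item every site of $\Sigma^-$ adjacent to $W^*\cup O$ lies in $W^*\cup B^*$;
\item $W^*$ contains no site $(i,1)$ with $i>b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The empty set is dispensable. We show that the union of two dispensable sets $W_1,W_2$ is dispensable. Suppose that $B=\cl S_{\Sigma^-\setminus(W_1\cup W_2)}$ misses the column $0$. For $i=1,2$, let $C_i$ be a component of $\cl S_{\Sigma^-\setminus W_i}\setminus B$ that meets this column. Let $w_i$ be one of its first invaded sites in the evolution in $\Sigma^-\setminus W_i$. All earlier invaded neighbors of $w_i$ lie in $B$. Since $w_i\notin B$, this forces $w_i\in W_{3-i}\setminus W_i$. Thus, for $i=1,2$,
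\begin{equation}\label{pairs}
C_i\cup X\ni w_i\quad\text{and}\quad W_i\cup O\ni w_{3-i}\quad\text{are disjoint connected sets avoiding $B$.}
\end{equation}
Let $e_i$ be an edge from $B$ to $w_i$, and let $e_O,e_X$ be the edges of the row $0$ from $S$ to $O$ and to $X$. In the planar graph $\Z\times\N_0$, contract the connected set $B$ to a point. In the cyclic order at this point, $e_X$ and $e_O$ are consecutive. After exchanging the indices if necessary, the order is $e_O,e_1,e_2,e_X$. By \eqref{pairs} with $i=1$, there are cycles through $e_1,e_X$ and through $e_2,e_O$ that meet only at the contracted point. They cross there, which contradicts the Jordan curve theorem.

Hence $W^*$ exists. Whether a set containing $W$ is dispensable depends only on the thresholds in $\Sigma^-\setminus W$, and therefore so does $\{W^*=W\}$. A site violating (i) could be added to $W^*$ without changing the evolution. Finally, $B^*$ contains a path in $\Sigma^-$ from $[a,b]\times\{1\}$ to the column $0$. Every path in $\Sigma^-$ from a site $(i,1)$ with $i>b$ to a neighbor of $O$ meets it, which gives (ii).
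\end{proof}

For $m\ge1$, define
\[
I=[1-m,m]\times\{0\},\qquad S=I-(6m,0),\qquad T=[1-3m,3m]\times\{n,n+1\}.
\]

\begin{lemma}[Reflection]\label{reflect}
Let $\mu\in\Pk$, $p=\Pm[S\too\Sigma\{0\}\times[1,n]]$ and $q=\Pm[I\too\Sigma T]$. Then
\[
\Pm[S\too\Sigma T]\ge p\bigl(1-\kappa^{-4}\sqrt{1-q}\bigr).
\]
If also \eqref{conf} holds and $n>R=R(\eps,\kappa,c_0)$, then $\Pm[S\too\Sigma T]\ge\frac12\kappa^Rp(q-\eps)$.
\end{lemma}

\begin{proof}
The reflection $\sigma(i,j)=(1-i,j)$ preserves $I$ and $T$. Let $p_M$ and $q_M$ be the versions of $p$ and $q$ for the domains $\Sigma^-$ and $\Sigma_M=\Sigma^-\cup\sigma\Sigma^-$. They converge to $p$ and $q$ as $M\to\infty$.

Fix a possible value $(W,B)$ of $(W^*,B^*)$, and let $D=W\cup\sigma W$. By Lemma~\ref{lowest}, the set $D\cup B\cup\sigma B$ contains the top row of $\Sigma_M$ and all neighbors of $D$ in $\Sigma_M\cup I$. For any thresholds whatsoever, induction on time therefore gives $\cl I_{\Sigma_M}\cap D\subset\cl{B\cup\sigma B}_D$. It follows that
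\[
\Pm[B\cup\sigma B\too DT]\ge q_M.
\]
The sets $D,B,\sigma B$ satisfy the assumptions of Section~\ref{s_coop}. By symmetry and Propositions~\ref{weakadd} and~\ref{asymadd},
\[
\Pm[B\too DT]\ge1-\kappa^{-4}\sqrt{1-q_M},\qquad\Pm[B\too DT^R]\ge\tfrac12(q_M-\eps),
\]
where the second bound requires \eqref{conf}. The event $\{(W^*,B^*)=(W,B)\}$ is independent of the thresholds in $D$, and on it $\cl B_D\subset\cl S_\Sigma$. These events are disjoint and have total probability $p_M$. We sum over them and let $M\to\infty$. For the second claim we then apply Lemma~\ref{gap}.
\end{proof}

\subsection{The crossing theorem}
We prove two statements at once. Consider laws $\mu_j\in\Pk$ and sizes $n=n_j\to\infty$, and evaluate the $j$-th member of a sequence of events under $\mu_j$. We pass to subsequences freely, so that the finitely many probabilities considered converge.
\begin{itemize}
\item In \emph{Case I}, a sequence of events is \emph{likely} if its probability tends to $1$.
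\item In \emph{Case II}, all $\mu_j$ satisfy \eqref{conf} with the same $c_0$, and a sequence is \emph{likely} if its probability has a positive limit.
\end{itemize}
In both cases the following rules hold for a bounded number of events or pieces.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} An intersection of likely increasing events is likely.
\item\label{L2} If a union of increasing events is likely, then one of them is likely.
\item\label{L3} Let $D$ be a rectangle and $T'$ a target that meets it. Let $S'$ be a path outside $D$ with $\dist(S',T')\to\infty$, divided into disjoint consecutive pieces $S'_i$. If $S'\too DT'$ is likely, then $S'_i\too DT'$ is likely for some $i$.
\end{enumerate}
Indeed, \ref{L1} and \ref{L2} follow from Harris' inequality, applied to the events and to their complements. Rule \ref{L3} follows by induction on the number of pieces. It uses Proposition~\ref{weakadd} in Case~I, and Proposition~\ref{asymadd} with Lemma~\ref{gap} in Case~II.

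\begin{proposition}[From short to long crossings]\label{rsw}
Fix $K\in\N$. In either case, assume that crossing a rectangle of length $n$ and width $Kn$ is likely. Then, along a subsequence, there are $n'\in[n/3,n]$ such that crossing a rectangle of length $2n'$ and width $n'$ is likely.
\end{proposition}

\begin{proof}
Let $m=\lfloor n/24\rfloor$. Consider the increasing event
\[
U(s)=\bigl\{I+(s,0)\too\Sigma[s+3m+1,\infty)\times\{n\}\bigr\},
\]
and let $U'(s)$ be its image under the reflection that exchanges the rows $1$ and $n$.

\step{Step 1: Either the conclusion holds or $U(0)$ is likely.}
Split the source of the upward crossing of $[1,Kn]\times[1,n]$ into boundedly many pieces of at most $2m$ sites. Apply \ref{L3} with the target $[1,Kn]\times\{n,n+1\}$. After a translation, we find that $I$ is likely to reach the row $n$ in $\Sigma$. By \ref{L2} and symmetry, either $U(0)$ or $I\too\Sigma T$ is likely.

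Assume the latter. If $I\too\Sigma T$, then $I$ reaches one of the columns $6m$ and $1-6m$, or else $[1-6m,6m]\times[1,n]$ is crossed upward. If this crossing is likely, the conclusion holds with $n'=12m$. Otherwise, by \ref{L2} and symmetry, $I$ is likely to reach the column $6m$. Then both events defining $p$ and $q$ in Lemma~\ref{reflect} are likely. By that lemma, with a small fixed $\eps$ in Case~II, $S\too\Sigma T$ is likely. Its translate by $(6m,0)$ is contained in $U(0)$.

\step{Step 2: Oblique crossings combine to a long one.}
Let $B=\cl{\{0\}\times[1,n]}_\Sigma$ and $s\ge-m$. Suppose that $U(s)$ occurs and that $B$ contains a site $(i,1)$ with $i\ge s+m$. Since $B$ is connected, it contains a path from $(i,1)$ to $(0,n)$. This path separates the source of $U(s)$ from its destination. By Lemma~\ref{stitch}, $B$ contains a site $(i',n)$ with $i'>s+3m$. The mirrored statement holds for $U'$.

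We start from $(0,1)\in B$ and use the $25$ events $U(-m),U'(m),U(3m),U'(5m),\dots$ in turn. On their intersection, $B$ reaches the column $50m$, and $50m\ge2n$ for large $n$. If $U(0)$ is likely, this intersection is likely by \ref{L1}, and the conclusion holds with $n'=n$.
\end{proof}

\section{Establishing the critical behavior}\label{s_crit}

\subsection{Crossing estimates}

\begin{proposition}[Blocking on all scales]\label{block}
Let $\mu\in\Pk$ be non-ballistic. Then $f(n,Kn)\le1-c(\kappa,K)$ for all $n,K\ge1$. Every box is confined with probability at least $c_0(\kappa)>0$, and shielded with probability at least $c_0(\kappa)$. Moreover, $\pi_n+\vartheta_n\le Cn^{-c}$ with constants depending only on $\kappa$.
\end{proposition}

\begin{proof}
Suppose that $f_{\mu_j}(n_j,Kn_j)\to1$ for non-ballistic $\mu_j\in\Pk$. Then $n_j\to\infty$, because $1-f(n,Kn)\ge\kappa^{Kn}$. Case~I of Proposition~\ref{rsw} now shows that some $\mu_j$ is ballistic, a contradiction. This proves the first claim.

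Let $c_1=c(\kappa,5)$. If $\Lambda_r$ is not confined, stop its evolution when it first reaches the boundary layer of $\Lambda_{2r}$. This shows that one of the four rotations of $[-2r,2r]\times[r+1,2r]$ is crossed outward. By Harris' inequality, $\Lambda_r$ is confined with probability at least $c_1^4$.

Next, $\Lambda_r$ fails to be shielded exactly when the ring $\Lambda_{2r+1}\setminus\Lambda_{2r}$ reaches it in the domain $\Lambda_{2r}$. Divide the ring into four consecutive straight pieces. Each alone reaches $\Lambda_r$ with probability at most $f(r,5r)$. Three applications of Proposition~\ref{weakadd} give $1-g(r)\ge\kappa^{24}c_1^4$.

Shielding of $\Lambda_r$ is determined by the thresholds in $\Lambda_{2r}\setminus\Lambda_{r-1}$, and confinement by those in $\Lambda_{2r+1}\setminus\Lambda_r$. The radii $r=3^j$ thus give independent trials for each property, and the power bounds follow.
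\end{proof}

\begin{proof}[Proof of \eqref{bxp} and \eqref{arms}]
By Lemma~\ref{degenerate}, Proposition~\ref{block} applies to a critical $\mu\ne\delta_2$. It gives the upper bounds and \eqref{conf}. By \eqref{wired}, we also have $\eps_0\le g(n)\le8n\pi_n$.

Suppose that $f(\rho n_j,n_j)\to0$. Then $n_j\to\infty$, since $f>0$. We use Case~II with $\mu_j=\mu$. As $g(n)\ge\eps_0$, rule \ref{L3} for the four pieces of the ring shows that $f(n,5n)$ is bounded below along a subsequence. Proposition~\ref{rsw} yields $n'\in[n/3,n]$ with $f(2n',n')\ge c$ along a further subsequence. By Lemma~\ref{chain},
\[
f(\rho n,n)\ge f(3\rho n',n')\ge c^{24\rho},
\]
a contradiction.
\end{proof}

\subsection{Invaded paths are long}
Shielded boxes prevent invaded paths from running straight. As in \cite{AB99}, this costs a fixed factor in length on each scale.

\begin{proof}[Proof of \eqref{tort}]
Let $M$ be a large integer and $L_k=M^{k+1}$. Let $x\in L_k\Z^2$. A \emph{$k$-passage at $x$} is a $*$-path in $\I(x+\Lambda_{10L_k})$ that starts in $x+\Lambda_{L_k}$ and stops on first reaching Euclidean distance at least $L_k$ from its start. Given a number $\ell_k$, call $x$ \emph{$k$-fast} if some $k$-passage at $x$ has fewer than $\ell_k$ steps. Put $u_k=(7M)^4\,\Pm[x\text{ is $k$-fast}]$. We take $\ell_0=1$, so that $u_0=0$.

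\step{Step 1: Decomposing a passage.}
Let $x\in L_{k+1}\Z^2$. By independence, outside an event of probability at most $(7M)^{-4}u_k^2$, any two $k$-fast points of $x+\Lambda_{3L_{k+1}}$ are within $\ell^\infty$-distance $20L_k$. Assume this. The union $F$ of the boxes $y+\Lambda_{L_k}$ over these points $y$ then has Euclidean diameter at most $32L_k$.

Cut a $(k+1)$-passage at $x$ into pieces as follows. From a point outside $F$, follow it until the distance from that point is at least $L_k$. Such a \emph{regular} piece has at least $\ell_k$ steps and displacement at most $L_k+2$. From a point in $F$, follow it until just after its last visit to $F$; this happens at most once. The final piece may be incomplete. Let $N$ be the number of regular pieces. If $N\le M$, the polygon through the cut points has length at most $(N+36)L_k$. Its endpoints are at least $ML_k$ apart, so in all cases $N\ge M-36$.

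\step{Step 2: Nearly straight passages are rare.}
If $N\le M$, the polygon stays within distance $C\sqrt M L_k$ of the segment joining its endpoints, with $C$ universal. Its edges have length at most $33L_k$. So every point of the segment is within distance $C\sqrt ML_k$ of $\I(x+\Lambda_{10L_{k+1}})$. Rounding the endpoints to $L_k\Z^2$ leaves at most $(7M)^4$ possible segments. Along each, place $c\sqrt M$ boxes of radius $C'\sqrt ML_k$ with disjoint doubles inside $x+\Lambda_{10L_{k+1}}$. For a suitable universal $C'$, none of the boxes along our segment can be shielded. By Proposition~\ref{block}, the probability that this happens for some segment is at most
\[
\eta=(7M)^4(1-c_0)^{c\sqrt M}.
\]

\step{Step 3: Iteration.}
Fix $M$ so that $(7M)^4\eta\le\frac14$. On each scale we may choose between the recursions
\[
\ell_{k+1}=(M+1)\ell_k,\quad u_{k+1}\le u_k^2+\tfrac14\qquad\text{and}\qquad\ell_{k+1}=(M-36)\ell_k,\quad u_{k+1}\le u_k^2.
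\]
Both preserve $u_k\le\frac12$. Choose $\beta,\gamma>0$ with $(M+1)^{1-\beta}(M-36)^\beta=M^{1+\gamma}$. To reach the scale $k$, use the second recursion for the last $\lfloor\beta k\rfloor$ steps and the first one before that. Then
\[
\ell_k\ge M^{(1+\gamma)k},\qquad u_k\le2^{-2^{\lfloor\beta k\rfloor}}.
\]
For large $n$, choose $k$ with $L_k\le n/2<L_{k+1}$. Every path in \eqref{tort} begins with a $k$-passage at one of the boundedly many points of $L_k\Z^2\cap\Lambda_{2n}$. A union bound finishes the proof.
\end{proof}

\subsection{Perturbing a critical law}
We use the inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS05}. Let $\Phi$ be a $\{0,1\}$-valued function of finitely many independent variables with finite ranges. Suppose that a randomized algorithm determines $\Phi$ and queries the variable $x$ with probability $\mathrm{Rev}_x$. Then
\[
\operatorname{Var}\Phi\le\sum_x\mathrm{Rev}_x\,\mathrm{Inf}_x,
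\]
where $\mathrm{Inf}_x$ is the probability that resampling the variable $x$ changes $\Phi$.

\begin{proof}[Proof of Theorem~\ref{main}(d)]
\step{Step 1: Adding weak sites makes the law ballistic.}
Let $\mu\in\Pk$ be critical and $\mu_s=(1-s)\mu+s\delta_1$. Suppose that $\mu_{s_0}$ is not ballistic, where we may assume $0<s_0\le\frac12$. For $s\le s_0$, the laws $\mu_s\in\mathcal P_{\kappa/2}$ are non-ballistic. So $\pi_n(s)\le Cn^{-c}$ uniformly in $s$, and we may take $c<1$.

Let $\Phi$ be the indicator of $0\in\I(\Lambda_n)$. Pick $k\in[1,n]$ uniformly and compute $\I(\Lambda_k)$, querying a site only once it has an invaded neighbor. If $0\notin\I(\Lambda_k)$, then $\Phi=0$. Otherwise query all sites of $\Lambda_n$. With the convention $\pi_{-1}=1$, \eqref{wired} gives
\[
\mathrm{Rev}_x\le\frac1n\sum_{k=1}^n\bigl(\pi_k+4\cdot\mathbf 1_{\{k\ge|x|_\infty\}}\pi_{k-|x|_\infty-1}\bigr)\le Cn^{-c}.
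\]
Let $a_x$ be the probability that $\Phi=0$ and that $\Phi$ becomes $1$ when $x$ is made weak. Then $\mathrm{Inf}_x\le2a_x$ by monotonicity, and $\pi_n'(s)=(1-s)^{-1}\sum_xa_x$. Hence $\pi_n'\ge cn^c\pi_n$ for large $n$. Integration gives $\pi_n(0)\le\exp(-cs_0n^c)$, which contradicts \eqref{arms}.

\step{Step 2: Bounds for nearby laws.}
Since $\tau(L,L)\ge L$, we may assume that $\eps$ is small. Put $n=\lfloor\eps^{-1/4}\rfloor$. The laws of the thresholds in $\Lambda_{10n}$ under $\mu$ and $\mu'$ differ by at most $C\eps^{1/2}$ in total variation. So \eqref{arms} gives $\pi_n(\mu')+\vartheta_n(\mu')\le C\eps^c$.

Call $v$ bad if the translate of \eqref{tort} by $nv$ fails. Lemma~\ref{peierls} applies under $\mu'$. If $\tau(L,L)<\infty$, an invaded path of at most $\tau(L,L)$ steps joins the source to the column $L$. Consider its part after its last visit to the column $\lfloor L/2\rfloor$. The sites $v$ for which this part meets $nv+\Lambda_n$ contain a self-avoiding $*$-path of $N=\lfloor L/(3n)\rfloor$ sites. With probability at least $1-CL^2e^{-N}$, at least half of them are not bad. Among these, at least $N/50$ have disjoint boxes $nv+\Lambda_{2n}$. For large $L$, \eqref{wired} and \eqref{tort} show that the invaded path spends at least $n^{1+c}$ steps in each of these boxes. Hence $\tau(L,L)\ge cn^cL$.
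\end{proof}

\section{The Ising domain wall is fractal at its depinning field}\label{s_rfim}

\begin{proof}[Proof of Theorem~\ref{rfim}]
\step{Step 1: There is exactly one critical field.}
The spin dynamics is \eqref{evol} for the law $\mu_H$ given by
\[
F_k(H)=\mu_H(\{1,\dots,k\})=\Pm[\xi_0>(4-2k)J-H],\qquad k=1,\dots,4.
\]
This family is continuous and monotone. As $H\to-\infty$ and $H\to\infty$, it tends to the pinned law $\delta_\infty$ and to the ballistic law $\delta_1$. It avoids $\delta_2$, because $\mu_H=\delta_2$ would confine $\xi_0$ to an interval of length $2J$. So there are real numbers $H_1\le H_2$ such that $\mu_H$ is pinned for $H<H_1$, critical for $H_1\le H\le H_2$, and ballistic for $H>H_2$.

Suppose $H_1<H_2$. By Lemma~\ref{degenerate}, $F_k(H_1)>0$ for all $k$. Since the support of $\xi_0$ is an interval, $F_k(H_2)>F_k(H_1)$ whenever $F_k(H_1)<1$. For small $s>0$ we thus have $F_k(H_2)\ge(1-s)F_k(H_1)+s$ for all $k$. By Theorem~\ref{main}(d), $\mu_{H_2}$ is ballistic, a contradiction. We set $H_c=H_1=H_2$.

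By \eqref{wired}, $\Pm[\max h_L>n]\le L\pi_n$, which gives (a). The time to reach the height $L$ is distributed as $\tau(L,L)$. So (c) follows from Theorem~\ref{main}(b) and (d). From now on let $H=H_c$.

\step{Step 2: Height and volume.}
To reach the height $kL$, the evolution has to cross $k$ stacked squares of side $L$. It reaches the height $n$ as soon as one of $\lfloor L/n\rfloor$ disjoint squares of side $n$ along the bottom is crossed. By \eqref{bxp} and independence, there is $\lambda=\lambda(\eps)\in(0,1)$ such that, for large $L$,
\begin{equation}\label{height}
\lambda L\le\max h_L\le L/\lambda
\end{equation}
with probability at least $1-\eps/4$. By \eqref{arms}, the expected number of plus sites up to the height $L/\lambda$ is at most $C\lambda^{-1}L^{2-c}$. After decreasing $c$, Markov's inequality gives the bound on $|\mathcal A_L|$.

\step{Step 3: Width.}
Let $r=\lceil\lambda'L\rceil$ with $0<\lambda'<\lambda/10$. Suppose that \eqref{height} holds and $\max h_L-\min h_L\le r$. Then all heights $h_L(i)$ are within $r$ of some $y\in r\Z$ with $2r<y\le2L/\lambda$. By \eqref{wired}, none of the boxes $(5ri,y)+\Lambda_r$ with $1\le5ri\le L$ is shielded. Their doubles are disjoint. By Proposition~\ref{block}, the probability that this happens for some $y$ is at most
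\[
2(\lambda\lambda')^{-1}(1-c_0)^{\lfloor L/(5r)\rfloor}.
\]
This is less than $\eps/4$ for small $\lambda'$ and large $L$.

\step{Step 4: Length of the wall.}
The infinite minus component and its complement in the strip are both connected. The edges between them therefore form a single dual path, so $\Gamma_L$ is $*$-connected. It contains the top plus site of every column.

Let $x$ be a highest site of $\Gamma_L$ and $n=\lfloor\lambda L/20\rfloor$. On \eqref{height}, the box $x+\Lambda_{10n}$ avoids the row $0$, so $\Gamma_L\subset\I(x+\Lambda_{10n})$. Moreover, $\Gamma_L$ contains a self-avoiding $*$-path from $x$ to the outside of $x+\Lambda_{2n}$. We apply \eqref{tort} to the at most $L^2/\lambda$ possible positions of $x$. Outside an event of vanishing probability, this gives $|\Gamma_L|\ge n^{1+c}$ on \eqref{height}. Halving $c$ completes the proof of (b).
\end{proof}

\begin{thebibliography}{OSSS05}

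\bibitem[AB99]{AB99} M.~Aizenman and A.~Burchard, H\"older regularity and dimension bounds for random curves, \emph{Duke Math. J.} 99 (1999), 419--453.

\bibitem[AW90]{AW90} M.~Aizenman and J.~Wehr, Rounding effects of quenched randomness on first-order phase transitions, \emph{Comm. Math. Phys.} 130 (1990), 489--528.

\bibitem[BPG12]{BPG12} G.~Bizhani, M.~Paczuski and P.~Grassberger, Discontinuous percolation transitions in epidemic processes, surface depinning in random media, and Hamiltonian random graphs, \emph{Phys. Rev. E} 86 (2012), 011128.

\bibitem[BT15]{BT15} T.~Bodineau and A.~Teixeira, Interface motion in random media, \emph{Comm. Math. Phys.} 334 (2015), 843--865.

\bibitem[DDS11]{DDS11} N.~Dirr, P.~W.~Dondl and M.~Scheutzow, Pinning of interfaces in random media, \emph{Interfaces Free Bound.} 13 (2011), 411--421.

\bibitem[DD98]{DD98} B.~Drossel and K.~Dahmen, Depinning of a domain wall in the 2d random-field Ising model, \emph{Eur. Phys. J. B} 3 (1998), 485--496.

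\bibitem[DRT19]{DRT19} H.~Duminil-Copin, A.~Raoufi and V.~Tassion, Sharp phase transition for the random-cluster and Potts models via decision trees, \emph{Ann. of Math.} 189 (2019), 75--99.

\bibitem[DST16]{DST16} H.~Duminil-Copin, V.~Sidoravicius and V.~Tassion, Absence of infinite cluster for critical Bernoulli percolation on slabs, \emph{Comm. Pure Appl. Math.} 69 (2016), 1397--1411.

\bibitem[FI26]{FI26} J.~Fischer and J.~Ingmanns, A sufficient criterion for ballistic behavior of forced geometric motions in random environments, arXiv:2611.32724 (2026).

\bibitem[Gra18]{Gra18} P.~Grassberger, Universality of critically pinned interfaces in two-dimensional isotropic random media, \emph{Phys. Rev. Lett.} 120 (2018), 200605.

\bibitem[JMS04]{JMS04} H.-K.~Janssen, M.~M\"uller and O.~Stenull, Generalized epidemic process and tricritical dynamic percolation, \emph{Phys. Rev. E} 70 (2004), 026114.

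\bibitem[JR91]{JR91} H.~Ji and M.~O.~Robbins, Transition from compact to self-similar growth in disordered systems: Fluid invasion and magnetic-domain growth, \emph{Phys. Rev. A} 44 (1991), 2538.

\bibitem[JR92]{JR92} H.~Ji and M.~O.~Robbins, Percolative, self-affine, and faceted domain growth in random three-dimensional magnets, \emph{Phys. Rev. B} 46 (1992), 14519.

\bibitem[KT23]{KT23} L.~K\"ohler-Schindler and V.~Tassion, Crossing probabilities for planar percolation, \emph{Duke Math. J.} 172 (2023), 809--838.

\bibitem[NTW17]{NTW17} C.~M.~Newman, V.~Tassion and W.~Wu, Critical percolation and the minimal spanning tree in slabs, \emph{Comm. Pure Appl. Math.} 70 (2017), 2084--2120.

\bibitem[OSSS05]{OSSS05} R.~O'Donnell, M.~Saks, O.~Schramm and R.~A.~Servedio, Every decision tree has an influential variable, \emph{Proc. 46th IEEE FOCS} (2005), 31--39.

\bibitem[QZZ12]{QZZ12} X.~P.~Qin, B.~Zheng and N.~J.~Zhou, Universality class of the depinning transition in the two-dimensional Ising model with quenched disorder, \emph{J. Phys. A} 45 (2012), 115001.

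\bibitem[Rus78]{Rus78} L.~Russo, A note on percolation, \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978), 39--48.

\bibitem[SW78]{SW78} P.~D.~Seymour and D.~J.~A.~Welsh, Percolation probabilities on the square lattice, \emph{Ann. Discrete Math.} 3 (1978), 227--245.

\end{thebibliography}
\end{document}
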